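\documentclass[a4paper]{article}

\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\as}{\operatorname{as}}

\begin{document}

\title{The size of non--removable intersections, affine area of symplectic shapes, and Hopf rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction and results}

Paternain, Polterovich and Siburg \cite{PPS} studied two objects attached to a fiberwise strictly convex hypersurface $\Sigma$ in a cotangent bundle. The first is the symplectic shape of the domain bounded by $\Sigma$, a convex set of cohomology classes. The second is a family of non--removable intersections: each boundary point of the shape determines an Aubry set in $\Sigma$ through which the Lagrangian submanifolds of that class must pass. Together, these sets sweep out a part $\cN$ of $\Sigma$. It may be all of $\Sigma$, it may contain a Cantor family of KAM tori, or it may have measure zero.

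We prove that the size of $\cN$ is governed by the curvature of the shape, through a sharp inequality of affine isoperimetric type. For a Riemannian torus, $\cN$ is the set of minimal geodesics up to a null set, and the inequality reads
$$
\text{proportion of minimal geodesics}\ \leq\
\frac{\text{centro--affine area of the shape}}{\text{centro--affine area of a ball}} .
$$
By the Blaschke--Santal\'o inequality, the right hand side is at most $1$. The case in which the left hand side equals $1$ is the subject of Hopf's conjecture, proved by E.~Hopf \cite{Hopf} in dimension two and by Burago and Ivanov \cite{BI} in general.

The inequality covers the whole range below this extreme case, and it cannot be improved at any level. It holds separately for each set of asymptotic directions. Moreover, equality on a single set of directions of positive centro--affine area forces the metric to be flat.

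\subsection{Preliminaries and basic notations}
\label{prelim}

Let $X$ be a closed connected manifold of dimension $n\geq 2$. Unless stated otherwise, \emph{we assume that $b_1(X)=n$}; the main example is the torus $\T^n$. We write $\theta:T^*X\to X$ for the projection and $\lambda$ for the Liouville form.

Let $\Sigma\subset T^*X$ be an \emph{optical} hypersurface. Thus $\Sigma$ bounds a compact domain $U$ whose fibers $U_x$ have smooth boundaries $\Sigma_x$ with positive definite second fundamental form. We suppose that the interior of $U$ contains the graph of a closed 1--form. After subtracting this form, the interior contains the zero section, and $\Sigma$ is the unit cosphere bundle of a Finsler metric, which need not be reversible.

For $z=(x,p)\in\Sigma$, let $v(z)\in T_xX$ be the vector with $p\cdot v(z)=1$ and $q\cdot v(z)\leq 1$ for all $q\in U_x$. The geodesic flow $\phi_t$ on $\Sigma$ runs along the characteristics, and its projected velocity is $v$. It preserves the measure $\mu=|\lambda\wedge(d\lambda)^{n-1}|/(n-1)!$, whose total mass is $n\vol(U)$. For a continuous function $f$ on $\Sigma$, the time average
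$$ \overline f(z):=\lim_{T\to\infty}\frac1T\int_0^T f(\phi_t z)\,dt $$
exists almost everywhere. So does the \emph{rotation vector} $\rho(z)\in H_1(X,\R)$, defined by $[\eta]\cdot\rho=\overline{\eta\cdot v}$ for all closed 1--forms $\eta$.

The \emph{shape} of the interior of $U$ is the set of Liouville classes of those Lagrangian submanifolds in it which are Lagrangian isotopic to the zero section. By \cite[Thm.~1.10, Cor.~1.11]{PPS}, it is open and convex, and each of its classes is represented by a closed 1--form with graph in the interior of $U$. We denote its closure by $K\subset H^1(X,\R)$. This is a convex body with $0$ in its interior. Its polar body
$$ B:=\{h\in H_1(X,\R)\mid a\cdot h\leq 1 \text{ for all } a\in K\} $$
is the unit ball of the stable norm.

Let $a\in\partial K$. Subtracting a closed form in the class $a$ turns $\Sigma$ into a minimizing hypersurface in the sense of \cite{PPS}. We write $\cA_a\subset\Sigma$ for its Aubry set, translated back. By \cite[Thm.~5.1]{PPS}, $\cA_a$ is contained in every Lagrangian submanifold of $U$ which is Lagrangian isotopic to the zero section and has Liouville class $a$. We call
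$$ \cN:=\bigcup_{a\in\partial K}\cA_a $$
the \emph{non--removable set} of $\Sigma$. Up to a null set, it consists of the points with $\rho(z)\in\partial B$, and for $X=\T^n$ it consists of the geodesics which minimize length in the universal cover (Proposition~\ref{same}).

Finally, we need the \emph{centro--affine area}. The set
$$ \Gamma:=\{(a,h)\in\partial K\times\partial B\mid a\cdot h=1\} $$
is a Lipschitz manifold of dimension $n-1$. Almost everywhere on it, $da\cdot dh$ is a nonnegative quadratic form. Let $\Omega$ be the volume measure of this form, $\Omega(K)$ its total mass, and $\Omega_B$ its projection to $\partial B$. No regularity of $K$ is required. In Euclidean terms,
\begin{equation}
\label{classical}
\Omega(K)=\int_{\partial K}\kappa^{1/2}\,(a\cdot u)^{-(n-1)/2}\,d\mathcal H^{n-1}(a),
\end{equation}
where $u$ is the outer unit normal and $\kappa$ is the almost everywhere defined Gauss curvature; see \cite{Hug,Lut} and Section~\ref{area}. We write $\epsilon_n$ for the volume of the Euclidean unit ball. Its centro--affine area is $s_n:=n\epsilon_n$.

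\subsection{The Riemannian case}

Let $\Sigma$ be the unit cosphere bundle of a Riemannian metric, and let $m:=\mu/\mu(\Sigma)$ be the Liouville probability measure.

\begin{thm}
\label{riem}
For every Borel set $E\subset\partial B$,
$$ m\{z\in\cN\mid \rho(z)\in E\}\ \leq\ \Omega_B(E)/s_n . $$
If equality holds for one set $E$ with $\Omega_B(E)>0$, then $X$ is a flat torus.
\end{thm}

Theorem~\ref{riem} is proved in Section~\ref{rigid}. Let $|K|$ and $|B|$ denote volumes with respect to any pair of dual bases.

\begin{cor}
\label{hopf}
For every Riemannian metric on $\T^n$, the proportion $m(\cN)$ of minimal geodesics satisfies
$$ m(\cN)\ \leq\ \frac{\Omega(K)}{s_n}\ \leq\ \frac{\sqrt{|K|\,|B|}}{\epsilon_n}\ \leq\ 1 . $$
Unless the metric is flat or $\Omega(K)=0$, the first inequality is strict.
\end{cor}

On a torus without conjugate points, all geodesics are minimal. The three inequalities are then equalities, so the torus is flat. This is the theorem of Burago and Ivanov, which is not used in our proof.

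At the other extreme, $\Omega$ vanishes on polytopes, and it is upper semicontinuous \cite{Lut}. Hence only a small proportion of the geodesics can be minimal once the shape is close to a given polytope, whatever the curvature of the metric may be.

The next result shows that no better bound in terms of $\Omega(K)$ exists. Its proof is given in Section~\ref{sharpness}.

\begin{thm}
\label{sharp}
For every $n\geq2$ and $r\in(0,1)$, there is a sequence of Riemannian metrics on $\T^n$ along which both $m(\cN)$ and $\Omega(K)/s_n$ converge to $r$.
\end{thm}

\subsection{The general case}

For an arbitrary optical hypersurface, the curvature of the fibers enters as well. Each convex body $U_x$ has its own centro--affine measure, which we regard as a measure $\Omega_x$ on $\Sigma_x$. Choose a smooth positive probability density $\sigma$ on $X$, and define a positive smooth function $w=w_\sigma$ on $\Sigma$ by
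\begin{equation}
\label{defw}
w^{(n+1)/2}\,d\mu=d\Omega_x\,d\sigma(x).
\end{equation}
In the Riemannian case, $w^{(n+1)/2}$ is simply $d\sigma/d\vol$. Our main result is the following; it is proved in Section~\ref{mainproof}.

\begin{thm}
\label{main}
For every optical hypersurface as above, every $\sigma$, and every Borel set $E\subset\partial B$,
$$ \int_{\cN\cap\rho^{-1}(E)}\overline w^{\,(n+1)/2}\,d\mu\ \leq\ \Omega_B(E). $$
\end{thm}

\begin{ex}
Let $\Sigma=\T^n\times\partial K$ be translation invariant, and let $\sigma$ be the Haar measure. Then $\cN=\Sigma$, $\rho=v$ and $\overline w=w$. By \eqref{defw}, equality holds for every $E$. Thus Theorem~\ref{main} is sharp for every flat Finsler metric.
\end{ex}

The measure $w\,d\mu$ has a classical meaning. If $\sigma=s(x)\,dx$ in a chart, then
\begin{equation}
\label{blaschke}
w\,d\mu=s(x)^{2/(n+1)}\,d\!\as_x\,dx ,
\end{equation}
where $d\!\as_x=\kappa^{1/(n+1)}d\mathcal H^{n-1}$ is Blaschke's affine area element of $\Sigma_x$. We write $A_\sigma$ for this measure. It does not change when $\Sigma$ is translated by a 1--form.

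\begin{cor}
\label{global}
$A_\sigma(\cN)^{\,n+1}\leq \big(n\vol(U)\big)^{n-1}\,\Omega(K)^2$.
\end{cor}

The right hand side involves only the symplectic volume and the symplectic shape of the domain.

\begin{ex}
Let $\Sigma=\{|p-\beta(x)|=1\}$ be a level of an exact magnetic flow above Ma\~n\'e's strict critical value. This means that its shape $K$ has an interior point $a_0$. Let $m$ be the invariant probability measure given by the Riemannian volume and the round measures on the fibers. If $\sigma$ is the normalized volume, then $A_\sigma$ is a multiple of $m$, and $A_\sigma(\Sigma)^{n+1}=s_n^2(n\vol(U))^{n-1}$. Corollary~\ref{global} gives, for every choice of $a_0$,
$$ m(\cN)^{(n+1)/2}\leq \Omega(K-a_0)/s_n . $$
\end{ex}

Finsler tori without conjugate points need not be flat, but a part of Hopf rigidity survives. The affine isoperimetric ratio of a convex body $C$ is
$$ i(C):=\as(\partial C)^{(n+1)/2}\,(n|C|)^{-(n-1)/2}. $$
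It is at most $s_n$, with equality only for ellipsoids \cite[Sect.~10.5]{Sch}.

\begin{cor}
\label{finsler}
If all geodesics of a Finsler metric on $\T^n$ are minimal, then $\Omega(K)\geq\min_x i(U_x)$.
\end{cor}

In this sense, the shape of a torus without conjugate points is at least as round as its least round fiber.

\subsection{Earlier work and the method of proof}

The question of making Hopf rigidity quantitative was taken up by Bialy \cite{Bialy}. Using Hopf's Riccati equation, he bounded the measure of the minimal geodesics for conformally flat metrics on tori, in terms of the conformal factor. On $\T^2$, relations between minimal geodesics and the regularity of the stable norm were found by Bangert \cite{Ban} and by Klempnauer and Schr\"oder \cite{KS}.

Two ideas in our argument come from elsewhere. Burago and Ivanov \cite{BI} compare the time average of a calibrating form along geodesics with its average over the fibers; they do this for the square of the form. Evans and Gomes \cite{EG} bound the mean square distance between a Mather measure and the Lagrangian graph of a nearby class by a second difference of the effective Hamiltonian.

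We apply the first comparison to a convex function concentrated at the maximal value of the form. The result is an upper bound for the Liouville measure of the orbits whose rotation vectors lie in a small cap of $B$. We then show that the centro--affine area is the largest measure on $\partial B$ obeying this bound. No Jacobi fields are needed.

\section{Centro--affine area and caps of convex bodies}
\label{area}

In this section, $K\subset\R^n$ is any convex body with $0$ in its interior, and $B$ is its polar.

\subsection{A parametrization of $\Gamma$}

Let $S:=\{y\mid \operatorname{dist}(y,K)=1\}$. For $y\in S$, let $a(y)$ be the nearest point of $K$, and put
$$ u(y):=y-a(y),\qquad h(y):=\frac{u(y)}{u(y)\cdot a(y)} . $$
The denominator is a value of the support function of $K$, so it is bounded away from zero. The maps $a,u,h$ are Lipschitz, and $S$ is a $C^{1,1}$ hypersurface with unit normal $u$. The map $y\mapsto(a(y),h(y))$ is a bi--Lipschitz homeomorphism $S\to\Gamma$ with inverse $(a,h)\mapsto a+h/|h|$. We identify $\Gamma$ with $S$.

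By Rademacher's theorem, $u$ is differentiable at almost every $y\in S$. There, $W:=du$ is a self--adjoint endomorphism of $T_yS=u^\perp$ with $0\leq W\leq I$. We have $da=I-W$, and $dh=W/(u\cdot a)$ modulo $u$. Hence the quadratic form $Q:=da\cdot dh$ has the matrix $W(I-W)/(u\cdot a)$, and
\begin{equation}
\label{dens}
d\Omega=\sqrt{\det Q}\;dy=\sqrt{J_aJ_h}\;dy ,
\end{equation}
where
$$ J_a:=|\det(a,da)|=(u\cdot a)\det(I-W),\qquad J_h:=|\det(h,dh)|=\frac{\det W}{(u\cdot a)^n}. $$
Formula \eqref{classical} is obtained by writing $\kappa=\det W/\det(I-W)$.

For $A\subset\partial K$, let $\widehat A:=[0,1]\cdot A$ be the cone over $A$.

\begin{lemma}
\label{cs}
For every Borel set $A\subset\partial K$, we have $\Omega(a^{-1}(A))\leq n\,(|\widehat A|\,|B|)^{1/2}$. In particular, $\Omega(K)\leq n\sqrt{|K||B|}$.
\end{lemma}

\begin{proof}
Almost every boundary point of a convex body has only one supporting hyperplane. Hence almost every point of $\partial K$ has only one preimage under $a$, and almost every point of $\partial B$ has only one preimage under $h$. The area formula, applied to $(r,y)\mapsto ra(y)$ and $(r,y)\mapsto rh(y)$ on $[0,1]\times S$, gives
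$$ \int_{a^{-1}(A)}J_a\,dy=n|\widehat A|,\qquad \int_S J_h\,dy=n|B| . $$
Now apply the Cauchy--Schwarz inequality to \eqref{dens}.
\end{proof}

\subsection{Measures with small caps}

For $a_0\in\partial K$, the quantity $1-a_0\cdot h\geq0$ is the depth of $h\in B$ below the supporting hyperplane given by $a_0$. We first estimate this depth from above.

\begin{lemma}
\label{depth}
Let $y_0\in S$ and $a_0:=a(y_0)$.
\begin{enumerate}
\item We have $1-a_0\cdot h(y)\leq L|y-y_0|^2$ for all $y\in S$, where $L$ depends only on $K$.
\item Suppose that $u$ is differentiable at $y_0$. Let $\xi\mapsto y(\xi)$ be the local inverse of the orthogonal projection $S\to T_{y_0}S$, with $y(0)=y_0$. Then, as $\xi\to0$,
$$ 1-a_0\cdot h(y(\xi))\leq \tfrac12 Q_{y_0}(\xi)+o(|\xi|^2). $$
\end{enumerate}
\end{lemma}

\begin{proof}
Take points $y_0,y_1,\dots,y_k\in S$, and write $a_i=a(y_i)$, $h_i=h(y_i)$. Since $a_i\cdot h_i=1\geq a_i\cdot h_{i-1}$, we have
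$$ 1-a_0\cdot h_k=\sum_{i=1}^k a_0\cdot(h_{i-1}-h_i)\leq\sum_{i=1}^k(a_i-a_0)\cdot(h_i-h_{i-1}). $$
For $k=1$, this gives the first claim, because $a$ and $h$ are Lipschitz.

For the second, fix $k$ and take $y_i=y(i\xi/k)$. By differentiability at $y_0$, the last sum equals
$$ \sum_{i=1}^k\frac{i}{k^2}\,Q_{y_0}(\xi)+o(|\xi|^2)=\frac{k+1}{2k}\,Q_{y_0}(\xi)+o(|\xi|^2). $$
Since $k$ is arbitrary, the claim follows.
\end{proof}

Write $r_+=\max(r,0)$, and set $C_n:=\int_{\R^{n-1}}(1-|\xi|^2/2)_+\,d\xi$. For a positive definite quadratic form $P$ on $\R^{n-1}$ and $t>0$, scaling gives
\begin{equation}
\label{model}
\int_{\R^{n-1}}\big(t-\tfrac12P(\xi)\big)_+\,d\xi=\frac{C_n\,t^{(n+1)/2}}{\sqrt{\det P}} .
\end{equation}

\begin{prop}
\label{caps}
Let $(Z,\mu)$ be a finite measure space. Let $\rho:Z\to\partial B$ and $\tau:Z\to[\tau_-,\tau_+]\subset(0,\infty)$ be measurable. Suppose that
\begin{equation}
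\label{caphyp}
\sup_{a\in\partial K}\int_Z\big(t\tau-(1-a\cdot\rho)\big)_+\,d\mu\leq (C_n+o(1))\,t^{(n+1)/2}
\end{equation}
as $t\to0$. Then $\rho_*(\tau^{(n+1)/2}\mu)\leq\Omega_B$.
\end{prop}

\begin{proof}
The hypothesis persists when $\tau$ is decreased. By monotone convergence, we may therefore assume that $\tau$ takes finitely many values $\tau_j$, on sets $Z_j$.

The continuous surjection $h:S\to\partial B$ has a Borel section; for instance, take the lexicographically smallest preimage. Composing it with $\rho$, we obtain a measurable map $Y:Z\to S$ with $h\circ Y=\rho$. It suffices to prove that $Y_*(\tau^{(n+1)/2}\mu)\leq\Omega$.

\medskip\noindent
\emph{Excluding a singular part:} Let $y_0\in S$, and let $r>0$ be small. Apply \eqref{caphyp} with $a=a(y_0)$ and $t=2Lr^2/\tau_-$. By the first part of Lemma~\ref{depth}, the integrand is at least $Lr^2$ on the set $\{|Y-y_0|\leq r\}$. Therefore,
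\begin{equation}
\label{frostman}
\mu\{|Y-y_0|\leq r\}\leq C r^{n-1},
\end{equation}
with $C$ independent of $y_0$ and $r$. It follows that each measure $Y_*(\mu|_{Z_j})$ has a bounded density $F_j$ with respect to the area on $S$.

\medskip\noindent
\emph{Bounding the density:} Let $y_0$ be a point of differentiability of $u$ and a Lebesgue point of every $F_j$. Almost every point of $S$ has these properties. Fix $\delta>0$, and put $P(\xi):=Q_{y_0}(\xi)+\delta|\xi|^2$. By the second part of Lemma~\ref{depth},
$$ 1-a(y_0)\cdot h(y(\xi))\leq \tfrac12P(\xi) $$
for all small $\xi$. The Jacobian of $\xi\mapsto y(\xi)$ is at least $1$. So, for small $t$, the integral in \eqref{caphyp} with $a=a(y_0)$ is at least
$$ \sum_j\int\big(t\tau_j-\tfrac12P(\xi)\big)_+F_j(y(\xi))\,d\xi . $$

Each kernel in this sum is $O(t)$ and is supported in a ball of radius $O(\sqrt t)$. By the Lebesgue point property and \eqref{model}, the sum equals
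$$ \frac{C_n\,t^{(n+1)/2}}{\sqrt{\det P}}\sum_j\tau_j^{(n+1)/2}F_j(y_0)+o(t^{(n+1)/2}). $$
Comparing with \eqref{caphyp}, and letting first $t$ and then $\delta$ tend to zero, we find
$$ \sum_j\tau_j^{(n+1)/2}F_j(y_0)\leq\sqrt{\det Q_{y_0}} . $$
In view of \eqref{dens}, this is the required inequality.
\end{proof}

\section{The non--removable set and rotation vectors}

We return to the setting of Section~\ref{prelim}. If the graph of a closed form $\eta$ lies in $U$, then $\eta\cdot v\leq1$ on $\Sigma$. Hence $\rho(z)\in B$ whenever $\rho(z)$ exists. Let
$$ M:=\{z\in\Sigma\mid \rho(z)\text{ exists and lies in }\partial B\}. $$
This is an invariant Borel set.

We use three standard facts from Aubry--Mather theory; see \cite[Sects.~3--4]{PPS}, \cite{Mat} and \cite{CIPP}. Let $\eta$ be a closed form in a class $a\in\partial K$.
\begin{enumerate}
\item There is a Lipschitz function $g$ on $X$, namely a weak KAM solution, such that $\eta+dg\in U$ almost everywhere and, for all $z\in\cA_a$ and all $T$,
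$$ \int_0^T\big(1-\eta\cdot v(\phi_tz)\big)\,dt=g(\theta\phi_Tz)-g(\theta z). $$
\item The support of an invariant probability measure on $\Sigma$ for which $1-\eta\cdot v$ has mean zero lies in the Mather set of $a$, and hence in $\cA_a$.
\item $B$ is the closed convex hull of the classes $[\gamma]/\operatorname{length}(\gamma)$ of nonconstant loops $\gamma$.
\end{enumerate}
The third fact is the dual form of the minimax formula for Ma\~n\'e's critical value \cite{CIPP}. In the Riemannian case, it is the duality for the stable norm of Federer and Gromov.

\begin{prop}
\label{same}
The sets $\cN$ and $M$ agree up to a null set. If $X=\T^n$, they also agree up to a null set with the set of points whose geodesics lift to minimal geodesics in $\R^n$.
\end{prop}

\begin{proof}
If $z\in\cA_a$ has a rotation vector, then $a\cdot\rho(z)=1$ by the first fact. So $z\in M$.

Conversely, by the ergodic decomposition, almost every $z$ is generic for an invariant probability measure whose support contains $z$. If such a point lies in $M$, choose $a\in\partial K$ with $a\cdot\rho(z)=1$. The second fact gives $z\in\cA_a$.

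Now let $X=\T^n$. For $z\in\cA_a$, a primitive of $\eta+dg$ on $\R^n$ increases at rate at most $1$ along every unit speed curve, and at rate $1$ along the lifted geodesic of $z$. This geodesic is therefore minimal.

Finally, suppose that $\rho(z)$ lies in the interior of $B$. By the third fact,
$$ \rho(z)=\sum_i t_i\frac{[\gamma_i]}{\operatorname{length}(\gamma_i)},\qquad t_i\geq0,\quad \sum_i t_i<1, $$
for finitely many loops $\gamma_i$. Start at $\theta z$ and run $\lfloor Tt_i/\operatorname{length}(\gamma_i)\rfloor$ times around each $\gamma_i$, using connecting paths of bounded length. The lift of this path has length at most $T\sum t_i+O(1)$. It ends within distance $o(T)$ of the point reached by the lifted geodesic at time $T$. Hence the geodesic is not minimal.
\end{proof}

\section{Averaging along characteristics---proof of Theorem~\ref{main}}
\label{mainproof}

We verify the hypothesis of Proposition~\ref{caps}, starting with an estimate in a single fiber.

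\begin{lemma}
\label{fiber}
As $t\to0$, uniformly in $x\in X$ and $q\in U_x$,
$$ \int_{\Sigma_x}\big(tw-(1-q\cdot v)\big)_+\,w^{-(n+1)/2}\,d\Omega_x\leq(C_n+o(1))\,t^{(n+1)/2}. $$
\end{lemma}

\begin{proof}
If $t\max w<1$, the integrand vanishes wherever $q\cdot v\leq0$. So it can only increase when $q$ is pushed radially out to $\Sigma_x$. We may thus assume that $q\in\Sigma_x$.

Consider the function $D(p):=1-q\cdot v(x,p)$ on $\Sigma_x$. By strict convexity, it is positive except at $p=q$. Since $p\cdot v=1$ and $v\cdot dp=0$, we have $p\cdot dv=0$. Hence $dD=(p-q)\cdot dv$, and the Hessian of $D$ at $q$ is $dp\cdot dv$. This form is positive definite, and its volume measure is $\Omega_x$ by definition.

In normal coordinates $\xi$ at $q$ for the metric $dp\cdot dv$, we therefore have
$$ D=\tfrac12|\xi|^2+O(|\xi|^3),\qquad d\Omega_x=(1+O(|\xi|))\,d\xi,\qquad w=w(x,q)+O(|\xi|). $$
The integrand is supported where $|\xi|=O(\sqrt t)$. By compactness of $\Sigma$, all these estimates are uniform in $(x,q)$. By \eqref{model}, the integral equals
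$$ C_n\,\big(t\,w(x,q)\big)^{(n+1)/2}\,w(x,q)^{-(n+1)/2}+O(t^{(n+2)/2}), $$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $a$ be an interior point of $K$. Represent it by a closed form $\eta$ whose graph lies in $U$, and consider the continuous function
$$ f:=tw-(1-\eta\cdot v) $$
on $\Sigma$. Since $\eta$ is closed, its time average is $\overline f=t\overline w-(1-a\cdot\rho)$.

We have $(\overline f)_+\leq\overline{f_+}$. By Birkhoff's theorem, $\overline{f_+}$ and $f_+$ have the same integral. Using \eqref{defw} and Lemma~\ref{fiber} with $q=\eta(x)$, we obtain
\begin{align*}
\int_\Sigma\big(t\overline w-(1-a\cdot\rho)\big)_+\,d\mu
&\leq\int_\Sigma f_+\,d\mu\\
&=\int_X\int_{\Sigma_x}f_+\,w^{-(n+1)/2}\,d\Omega_x\,d\sigma(x)\\
&\leq(C_n+o(1))\,t^{(n+1)/2}.
\end{align*}
The error term depends neither on $a$ nor on $\eta$. The left hand side is continuous in $a$, so the same bound holds for all $a\in\partial K$.

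Restricting the integral to $M$, we get \eqref{caphyp} for $Z=M$ and $\tau=\overline w$. The theorem now follows from Propositions~\ref{caps} and~\ref{same}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{global}]
Since $M$ is invariant, H\"older's inequality and Theorem~\ref{main} give
$$ A_\sigma(\cN)=\int_M w\,d\mu=\int_M\overline w\,d\mu\leq\mu(M)^{\frac{n-1}{n+1}}\,\Omega(K)^{\frac2{n+1}} . $$
It remains to use $\mu(M)\leq n\vol(U)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finsler}]
The expression $\as(\Sigma_x)^{(n+1)/(n-1)}dx$ is a well defined positive density on $X$. Let $I$ be its integral, and let $\sigma$ be the density divided by $I$. By \eqref{blaschke}, $A_\sigma(\Sigma)=I^{(n-1)/(n+1)}$.

Since $\cN$ has full measure, Corollary~\ref{global} gives $\Omega(K)^2\geq\big(I/(n\vol(U))\big)^{n-1}$. On the other hand,
$$ I=\int_X i(U_x)^{2/(n-1)}\,n|U_x|\,dx\ \geq\ n\vol(U)\,\min_x i(U_x)^{2/(n-1)} . $$
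Combining the two inequalities proves the claim.
\end{proof}

\section{Rigidity---proof of Theorem~\ref{riem}}
\label{rigid}

Let $\Sigma$ be Riemannian, and write $dx$ for the Riemannian volume normalized to total mass $1$. Here $\Omega_x$ is the round measure on $\Sigma_x$, and $\mu=s_n\vol(X)\,m$.

Given a positive smooth function $\psi$ on $X$, apply Theorem~\ref{main} with $\sigma$ proportional to $\psi^{(n+1)/2}dx$. Then $w$ is a constant multiple of $\psi$, and the theorem becomes
\begin{equation}
\label{weighted}
\int_{M\cap\rho^{-1}(E)}\overline\psi^{\,(n+1)/2}\,dm\ \leq\ \frac{\Omega_B(E)}{s_n}\int_X\psi^{(n+1)/2}\,dx .
\end{equation}
The choice $\psi=1$ proves the inequality in Theorem~\ref{riem}. The other choices will settle the case of equality.

\subsection{The distribution of minimal geodesics in the base}

Put $\nu:=\rho_*(m|_M)$. We have just shown that $\nu=F\,\Omega_B/s_n$ with $0\leq F\leq1$. Disintegrate
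$$ m|_M=\int_{\partial B} m_h\,d\nu(h). $$
Since $\rho$ is invariant, for $\nu$--almost every $h$ the measure $m_h$ is an invariant probability measure concentrated on $\{\rho=h\}$. Let $\pi_h:=\theta_*m_h$ be its projection to $X$.

\begin{prop}
\label{lq}
For $\nu$--almost every $h$, the measure $\pi_h$ has a density with respect to $dx$, and
$$ F(h)\ \leq\ \Big(\int_X\Big(\frac{d\pi_h}{dx}\Big)^{\frac{n+1}{n-1}}dx\Big)^{-\frac{n-1}2}. $$
In particular, $\pi_h=dx$ for $\nu$--almost every $h$ with $F(h)=1$.
\end{prop}

\begin{proof}
Inequality \eqref{weighted} holds for all $E$. Hence, for $\nu$--almost every $h$,
$$ F(h)\int\overline\psi^{\,(n+1)/2}\,dm_h\leq\int_X\psi^{(n+1)/2}\,dx . $$
By invariance, $\int\overline\psi\,dm_h=\int\psi\,d\pi_h$. Jensen's inequality now gives
$$ \int_X\psi\,d\pi_h\leq F(h)^{-2/(n+1)}\,\|\psi\|_{L^{(n+1)/2}} ; $$
note that $F>0$ almost everywhere with respect to $\nu$.

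Let $\psi$ run through a countable uniformly dense set. We conclude that, for $\nu$--almost every $h$, this bound holds for all continuous $\psi\geq0$ at once. The exponent dual to $(n+1)/2$ is $(n+1)/(n-1)$, so the first claim follows by duality.

For the second, recall that a probability density whose $L^q$ norm is at most $1$ for some $q>1$ is constant.
\end{proof}

\subsection{The case of equality}

Suppose that equality holds in Theorem~\ref{riem} for a set $E$ with $\Omega_B(E)>0$. Then $F=1$ almost everywhere on $E$. After removing an $\Omega_B$--null set from $E$, we may assume that $m_h$ is as above and $\pi_h=dx$ for all $h\in E$.

For $a\in H^1(X,\R)$, let $\zeta_a$ be the harmonic form in the class $a$. It minimizes the $L^2(dx)$ norm in its class. Every interior point of $K$ has a representative of pointwise norm less than $1$. Hence $\|\zeta_a\|_{L^2}\leq1$ for all $a\in K$.

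Now let $(a,h)\in\Gamma$ with $h\in E$. Then
$$ 1=a\cdot h=\int\zeta_a\cdot v\,dm_h\leq\int_X|\zeta_a|\,d\pi_h=\int_X|\zeta_a|\,dx\leq\|\zeta_a\|_{L^2}\leq1 . $$
All these inequalities are equalities, so $|\zeta_a|\equiv1$. Thus the closed set
$$ A:=\{a\in\partial K\mid |\zeta_a|\equiv1\} $$
satisfies $\Omega(a^{-1}(A))\geq\Omega_B(E)>0$. By Lemma~\ref{cs}, the cone $\widehat A$ has positive volume in $H^1(X,\R)$.

For any two points $x,x'\in X$, the quadratic form $a\mapsto|\zeta_a(x)|^2-|\zeta_a(x')|^2$ vanishes on $\widehat A$. Hence it vanishes identically, and every harmonic 1--form has constant length.

It remains to repeat a well known argument (cf.\ \cite{NV}). Since $b_1(X)=n$, an $L^2$--orthonormal basis of harmonic 1--forms is an orthonormal coframe at every point. These forms are closed, so the dual vector fields commute. They generate a transitive, locally free action of $\R^n$, which identifies $X$ isometrically with the quotient of Euclidean space by a lattice. This completes the proof of Theorem~\ref{riem}.
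\hfill\qed

\begin{proof}[Proof of Corollary~\ref{hopf}]
The first inequality and its strictness follow from Theorem~\ref{riem} with $E=\partial B$. The second is Lemma~\ref{cs}. The body $K$ is centrally symmetric, so the third is the Blaschke--Santal\'o inequality $|K||B|\leq\epsilon_n^2$; see \cite[Sect.~10.5]{Sch}.
\end{proof}

\section{Tori with a thin fast layer---proof of Theorem~\ref{sharp}}
\label{sharpness}

Write covectors on $\T^n=\R^n/\Z^n$ as $p=(p',p_n)$. For $s\in(0,1)$, let $r(s)$ be the proportion of the Euclidean unit sphere on which $|p'|<s$. The function $r$ is continuous and takes every value in $(0,1)$.

Fix $s$. For small $\delta>0$, choose a smooth function $\varphi_\delta:\R/\Z\to[1,s^{-2}]$ which attains the value $s^{-2}$ and equals $1$ outside an interval of length $\delta$. Consider the Riemannian metric with unit cosphere bundle
$$ \Sigma_\delta:=\{\varphi_\delta(x_n)|p'|^2+p_n^2=1\}. $$
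We attach the index $\delta$ to the associated objects.

\medskip\noindent
\emph{The minimal geodesics:} For $|a'|<s$, the two closed forms
$$ \eta=a'\cdot dx'\pm\sqrt{1-\varphi_\delta(x_n)|a'|^2}\;dx_n $$
have graphs in $\Sigma_\delta$. These graphs are invariant, $\eta\cdot v=1$ on them, and $[\eta]\in K_\delta$. So all their points which have a rotation vector belong to $M_\delta$.

Outside the layer where $\varphi_\delta\neq1$, the graphs fill the proportion $r(s)$ of each fiber. The layer has volume at most $\delta$. Therefore,
\begin{equation}
\label{lower}
\liminf_{\delta\to0}m(\cN_\delta)\geq r(s).
\end{equation}

\medskip\noindent
\emph{The shape:} A closed form with graph in $U_\delta$ can be averaged over the translations in $x'$. By convexity, its graph remains in $U_\delta$. This shows that
$$ K_\delta=\{|a'|\leq s,\ |a_n|\leq G_\delta(a')\},\qquad G_\delta(a'):=\int_0^1\sqrt{1-\varphi_\delta(x_n)|a'|^2}\,dx_n . $$
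As $\delta\to0$, the functions $G_\delta$ converge to $\sqrt{1-|a'|^2}$ uniformly on $\{|a'|\leq s\}$, and in $C^2$ on $\{|a'|\leq s'\}$ for every $s'<s$. The body $K_\delta$ lies between the Euclidean balls of radii $s$ and $1$. In particular, $|B_\delta|\leq\epsilon_ns^{-n}$.

Fix $s'<s$, and split the integral \eqref{classical} over $\partial K_\delta$ into three parts.
\begin{enumerate}
\item The part $\{|a'|=s\}$ lies on a cylinder and contributes nothing.
\item The contribution of $\{|a'|\leq s'\}$ converges to $s_nr(s')$.
\item The cone over $\{s'<|a'|<s\}$ has volume at most $\epsilon_n(r(s)-r(s'))+o(1)$. By Lemma~\ref{cs}, this part contributes at most $s_ns^{-n/2}(r(s)-r(s'))^{1/2}+o(1)$.
\end{enumerate}
Letting first $\delta\to0$ and then $s'\to s$, we obtain
$$ \limsup_{\delta\to0}\Omega(K_\delta)/s_n\leq r(s). $$
Together with \eqref{lower} and Corollary~\ref{hopf}, this shows that both quantities converge to $r(s)$.
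\hfill\qed

\section{Other Betti numbers and other hypersurfaces}

The averaging argument of Section~\ref{mainproof} and the estimate \eqref{frostman} do not use the assumption $b_1(X)=n$. If $b_1(X)<n$, then $S$ has dimension less than $n-1$, and \eqref{frostman} forces $\mu(\cN)=0$. If $b_1(X)>n$, the estimate remains true but no longer bounds the total mass. Our method gives no upper bound for $\mu(\cN)$ in that case.

\begin{que}
Can the non--removable set of a smooth optical hypersurface have positive measure when $b_1(X)>\dim X$?
\end{que}

We have described the case of equality only for Riemannian metrics. For general optical hypersurfaces, equality on a proper subset of $\partial B$ cannot imply flatness. Indeed, a flat Finsler metric can be modified in one cone of directions without affecting the invariant tori in another. The global problem remains.

\begin{que}
Suppose that $\cN$ has full measure and that equality holds in Theorem~\ref{main} for $E=\partial B$ and some $\sigma$. Can $\Sigma$ be made translation invariant by a diffeomorphism $X\to\T^n$ and a translation by a closed 1--form?
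\end{que}

\end{document}
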